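\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\oo}{\mathfrak{o}}
\newcommand{\dG}{d\Gamma}
\newcommand{\one}{\mathbf{1}}
\newcommand{\ang}[1]{\langle #1\rangle}

\begin{document}

\title[Landau's criterion for the periodic 3D Bose gas]{On Landau's criterion for the periodic 3D Bose gas: superfluidity for all times}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the many-body Schr\"odinger dynamics of a dilute Bose gas on the three-dimensional torus, stirred by a weak obstacle which moves with constant velocity. Hard spheres are allowed, and the size of the torus ranges from the Gross-Pitaevskii scale to a small power beyond it. We prove that if the obstacle is slower than sound, then the gas stays condensed and at rest for exponentially long times. Unless the speed lies in a set of exponentially small measure, it does so for all times. The bounds on the energy and momentum transferred to the gas do not grow with the volume. The threshold is sharp: above the speed of sound we derive the drag predicted by Astrakharchik and Pitaevskii.

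The proof rests on a lower bound for the energy-momentum spectrum at macroscopic momenta. This bound produces a barrier around the state at rest. We show that the tunnelling amplitude through the barrier is much smaller than the inverse of the number of available states, and we remove the remaining resonances by varying the speed.
\end{abstract}

\keywords{Superfluidity, Landau's criterion, Bose-Einstein condensation, Gross-Pitaevskii regime, hard spheres, metastability}
\maketitle

\section{Introduction}

\subsection{Setup of the problem}
Let $\Lambda=(\mathbb{R}/L\mathbb{Z})^3$ with $L\ge1$. We consider $N$ bosons in $\Lambda$ at density $n=N/L^3$, with Hamiltonian and total momentum
$$H=\sum_{j=1}^N(-\Delta_{x_j})+\sum_{i<j}V_n(x_i-x_j),\qquad V_n(x)=n^2V(nx),\qquad P=\sum_{j=1}^N(-i\nabla_{x_j}).$$
The potential $V:\mathbb{R}^3\to[0,\infty]$ is radial, measurable and compactly supported. It equals $+\infty$ on a ball $\{|x|<r_0\}$, where $r_0=0$ is allowed, and it is bounded elsewhere. We define $H$ by its quadratic form on the symmetric $H^1$ functions which vanish where the interaction is infinite. It has compact resolvent and commutes with $P$. Its lowest eigenvalue is denoted by $E_0$.

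We normalize the scattering length of $V$ to be $1/(8\pi)$, so that $V_n$ has scattering length $a=1/(8\pi n)$. This amounts to measuring lengths in units of the healing length. The gas parameter $na^3$ is a constant times $n^{-2}$, so $n\to\infty$ is the dilute limit. For fixed $L$ it is the \emph{Gross-Pitaevskii limit} on the torus, with effective equation $i\partial_tu+\Delta u=|u|^2u$. Bogoliubov's dispersion relation is
$$\omega(q)=\sqrt{|q|^4+2|q|^2},$$
and the \emph{speed of sound} is $\sqrt2$.

The obstacle is a real Schwartz function $U$ on $\mathbb{R}^3$ whose Fourier transform $\widehat U(q)=\int Ue^{-iq\cdot x}dx$ satisfies $|\widehat U(q)|\le Ce^{-\gamma|q|}$ for some $\gamma>0$. A Gaussian is an example. We periodize $U$ and remove an irrelevant constant:
$$U_L(x)=\sum_{q\in\Lambda^*\setminus\{0\}}U_q\,e^{iq\cdot x},\qquad U_q=L^{-3}\widehat U(q),\qquad\Lambda^*=\tfrac{2\pi}{L}\mathbb{Z}^3.$$
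Given a strength $\varepsilon\ge0$ and a velocity $v\in\mathbb{R}^3$, we study
\begin{equation}\label{eq:schr}
\begin{cases}
i\partial_t\Psi_t=\big(H+\varepsilon\sum_{j=1}^NU_L(x_j-vt)\big)\Psi_t\\
\Psi_0=\text{any normalized ground state of }H.
\end{cases}
\end{equation}
We write $\ang{A}_t=\ang{\Psi_t,A\Psi_t}$, and we let $\mathcal N_+$ be the number of particles outside the constant orbital.

\subsection{Statement of main result}
The first theorem says that a subsonic obstacle does not set the gas in motion.

\begin{theorem}\label{thm:1}
There is an absolute constant $\kappa>0$ with the following property. Given $V$, $U$ and $0<s_0<\sqrt2$, there exist $\varepsilon_0,c,C,n_0>0$ such that the following holds whenever
$$n\ge n_0,\qquad1\le L\le n^\kappa,\qquad0\le\varepsilon\le\varepsilon_0.$$
Let $e$ be a unit vector, let $v=se$ with $0\le s\le s_0$, and put $\Gamma=nL^{-3/2}$. Then the estimates
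\begin{equation}\label{eq:main}
\ang{H}_t-E_0+\ang{|P|}_t\le Cn(\varepsilon^2+n^{-\kappa}),\qquad\frac{\ang{\mathcal N_+}_t}{N}\le C\Big(\frac{\varepsilon^2}{L}+n^{-\kappa}\Big)
\end{equation}
hold
\begin{enumerate}
\item[(i)] for every $s$ and all $|t|\le e^{c\Gamma}$;
\item[(ii)] for all $t\in\mathbb{R}$, if $s$ lies outside a set of Lebesgue measure at most $e^{-c\Gamma}$. This set depends on $N,L,\varepsilon,e$, but not on $\Psi_0$.
\end{enumerate}
\end{theorem}

For fixed $L$, the time in (i) is exponential in $N$. By the Borel-Cantelli lemma, along any admissible sequence $(N,L_N)$ with $N\to\infty$, almost every speed satisfies (ii) for all large $N$.

The second theorem shows that the speed of sound is the exact threshold. Define
\begin{equation}\label{eq:WL}
\mathcal W_L(t)=\frac{2}{L^3}\sum_{q\in\Lambda^*\setminus\{0\}}|q|^2|\widehat U(q)|^2\,\frac{1-\cos\big(t(\omega(q)-q\cdot v)\big)}{(\omega(q)-q\cdot v)^2},
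\end{equation}
where the quotient is $t^2/2$ if the denominator vanishes.

\begin{theorem}\label{thm:2}
For fixed $L\ge1$, $v\in\mathbb{R}^3$ and $t\ge0$,
\begin{equation}\label{eq:work}
\lim_{\varepsilon\to0}\ \limsup_{n\to\infty}\Big|\frac{\ang{H}_t-E_0}{n\varepsilon^2}-\mathcal W_L(t)\Big|=0.
\end{equation}
If $|v|>\sqrt2$ and $\int U\ne0$, then
\begin{equation}\label{eq:drag}
\lim_{t\to\infty}\lim_{L\to\infty}\frac{\mathcal W_L(t)}{t}=\frac1{4\pi^2}\int_{\mathbb{R}^3}|q|^2|\widehat U(q)|^2\,\delta\big(\omega(q)-q\cdot v\big)\,dq>0.
\end{equation}
In particular, for such $v$ and $U$ there is no constant $C$, independent of $L$ and $t$, for which the first bound in \eqref{eq:main} holds for all small $\varepsilon$ and large $n$.
\end{theorem}

\begin{remark}
Theorem \ref{thm:1} does not follow from conservation of energy. In the frame of the obstacle, the conserved energy contains the term $-v\cdot P$. When $L|v|$ is large, it is lowered by about $N|v|^2/4$ if the whole gas moves with the obstacle. The initial state therefore lies an extensive amount above the ground state. A normal fluid would end up with momentum close to $Nv/2=nL^3v/2$, whereas the bound in \eqref{eq:main} does not grow with $L$.
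\end{remark}

\begin{remark}
Let $k\in\Lambda^*$. By Galilean invariance, the case $v=-2k$ describes the flow of $e^{ik\cdot\sum x_j}\Psi_0$ past a static obstacle. Part (i) then gives persistent currents with an exponentially long lifetime. At these velocities, time reversal makes the flows $k$ and $-k$ exactly resonant. For this reason we do not expect (ii) to hold at every speed.
\end{remark}

\begin{remark}
We do not reach the thermodynamic limit, since $L\le n^\kappa$. We have not tried to optimize $\kappa$. The obstacle is analytic, and it is weak in the sense that $\varepsilon_0$ is a small constant independent of $N$ and $L$.
\end{remark}

\subsection{Motivation for the problem and previously known results}

\subsubsection{Link with the derivation of the Gross-Pitaevskii equation}
Erd\H{o}s, Schlein and Yau \cite{ESY} derived the time-dependent Gross-Pitaevskii equation on $\mathbb{R}^3$ from the $N$-body dynamics. Quantitative versions were obtained in \cite{Pickl,BdOS,BS,BK}. On the three-dimensional torus, Gressman, Sohinger and Staffilani \cite{GSS} proved a uniqueness theorem for the Gross-Pitaevskii hierarchy, and Sohinger \cite{So} completed the derivation for a softer scaling of the interaction.

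These results concern bounded times, or times which grow at most logarithmically with $N$. Estimates which are uniform in time, such as those of Dietze and Lee \cite{DL} in the mean-field regime, use dispersive decay. On the torus there is no such decay. Yet the torus is the natural setting for frictionless flow, which is a statement about very long times. Stability of a flow under the Gross-Pitaevskii equation does not settle the matter, because the $N$-body system can tunnel out of a classically stable state. Theorem \ref{thm:1} controls this effect.

\subsubsection{Physical interpretation and previously known results}
Landau \cite{Landau} argued that a body which moves more slowly than $\inf\omega(q)/|q|$ cannot create excitations, and hence feels no friction. Bloch \cite{Bloch} explained persistent currents on a ring by barriers in the lowest energy as a function of total momentum. Formula \eqref{eq:drag} is the perturbative prediction of Astrakharchik and Pitaevskii \cite{AP}.

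The rigorous many-body results that we know of are static. Lieb, Seiringer and Yngvason \cite{LSY} proved superfluidity in the Gross-Pitaevskii limit, in the sense of the response of the ground state energy to a small twist of the boundary conditions. Bogoliubov's spectrum was established in \cite{Sei,BBCS}, for excitation energies much smaller than $N$. An obstacle of fixed strength supplies an energy of order $N$ in that limit, so it lies outside this range. Conjectures on the energy-momentum spectrum in the thermodynamic limit are discussed in \cite{CDZ}. A proof of condensation in that limit was recently given in the preprint \cite{OAI}.

On the dynamical side, Fr\"ohlich and Gang \cite{FG1,FG2} proved ballistic motion and Cherenkov friction for a tracer particle in an effective field model. Lampart, Pickl and Spruck \cite{LPS} derived the effective dynamics of an impurity in a large-volume mean-field limit. To our knowledge, Theorems \ref{thm:1} and \ref{thm:2} are the first derivation of Landau's criterion from the many-body Schr\"odinger evolution.

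\subsection{Main ideas of the proof}
The key estimate is Proposition \ref{prop:landau}. Up to small errors, it states that
$$H-E_0\ge(1-\delta)\sqrt2\,\min(|P|,p_*n),$$
where $p_*>0$ does not depend on $L$. We first bound $H-E_0$ from below by the kinetic energy of the low modes plus the energy of density fluctuations, both with sharp constants. This step adapts arguments of Dyson, Lieb, Seiringer and Yngvason \cite{LSSY}. Coherent states, used as in \cite{LS}, then reduce the problem to an inequality for classical fields. Inequalities of this kind are known from the theory of travelling waves \cite{BGS,Maris}. We give a short proof on the torus.

For $|v|<\sqrt2$ we obtain a barrier of height and width of order $n$ in the variable $P$. The advantage of this variable is that it commutes with the interaction, however singular that is. Only the obstacle changes $P$, and an Agmon estimate bounds the tunnelling amplitude by $e^{-c\Gamma}$.

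To reach infinite times we use Bose statistics. The number of states with energy $O(N)$ is only $\exp(CL^3n^{3/5})$, which is much less than $e^{c\Gamma}$. Levels on the two sides of the barrier carry different momenta, so they cross transversally as the speed varies. For most speeds no two of them are close enough to mix, and every eigenfunction lives on one side. Localization by detuning is classical for double wells \cite{JMS,Simon}. Yin, Nandkishore and Lucas \cite{YNL} combined it with energy barriers and level counting in a spin model built from error-correcting codes. We borrow that mechanism, with the velocity in the role of their random perturbation.

For Theorem \ref{thm:2}, we dress the annihilation operators with Dyson's nearest-neighbour correlation factor and compute their equations of motion.

\subsection{Organization of the paper}
Section \ref{sec:not} contains notation and standard tools. The energy-momentum bound is proved in Section \ref{sec:em}. Theorem \ref{thm:1} is proved in Section \ref{sec:main}, and Theorem \ref{thm:2} in Section \ref{sec:super}.

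\section{Some notation and tools from many-body theory}\label{sec:not}

\subsection{Conventions and scales}
The notation $A\lesssim B$ means $A\le CB$, where $C$ may depend on $V,U,s_0$ and on the parameter $\delta$ below. The symbol $\oo$ denotes any quantity of size $O(L^{C'}n^{-c'})$ with absolute constants $C',c'>0$. Only finitely many pairs $(C',c')$ occur. We choose $\kappa$ so small that $\oo=O(n^{-\kappa})$ whenever $L\le n^\kappa$, and we always take $n$ large. Note that $\oo N=\oo n$ and $\sqrt{\oo}=\oo$. Inner products are antilinear in the first variable.

Let $e_q=L^{-3/2}e^{iq\cdot x}$ and $p=-i\nabla$. Let $\Pi_R$ be the projection onto $|p|\le R$, and let $\dG(A)=\sum_jA_j$. The following inequalities hold uniformly in $L,R\ge1$:
$$\|\Pi_Rg\|_\infty\lesssim R^{3/2}\|g\|_2,\qquad\|\Pi_Rg\|_2\lesssim R^{3/2}\|g\|_1,\qquad\|g\|_6\lesssim\|g\|_{H^1}.$$
We fix the scales
$$S=n^{1/100},\qquad R=n^{4/100},\qquad M\sim n^{4/100},\qquad r\sim n^{-1/10},\qquad\ell=n^{-1/3-1/20},$$
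in such a way that $L/r$ and $M'=Mnr^3$ are integers.

We divide $\Lambda$ into cubes $Q$ of side $r$. Let $\rho=n^{-1}\sum_j\delta_{x_j}$ be the empirical density, and let $\rho_r$ be its average on each cube. We put
$$\Theta(y)=y\min(y,M)-2y+1=(\min(y,M)-1)^2+(M-2)(y-M)_+,\qquad K=H-\tfrac N2.$$
Let $Z$ be the number of particles which have another particle within distance $3\ell$. For fixed $x_2,\dots,x_N$, the set of such positions $x_1$ has measure $\lesssim N\ell^3$. H\"older's and Sobolev's inequalities give $Z\lesssim(N\ell^3)^{2/3}(H+N)$, and therefore
\begin{equation}\label{eq:Z}
MZ\le\oo(H+N).
\end{equation}
We also use Dyson's upper bound for periodic boxes \cite[Theorem 2.2]{LSSY}, which states that $E_0\le4\pi anN\big(1+C(na^3)^{1/3}\big)$ when $na^3$ is small. In our units it gives
\begin{equation}\label{eq:upper}
E_0\le\tfrac N2+\oo n.
\end{equation}

\subsection{The scattering solution}
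Let $f$ be the radial solution of $\Delta f=\frac12V_nf$ in $\{|x|<\ell\}$ which vanishes on the hard core and equals $1$ at $|x|=\ell$. We extend it by $1$. It is Lipschitz and radially nondecreasing, and outside the support of $V_n$ it equals $(1-a/|x|)/(1-a/\ell)$ up to $|x|=\ell$; see \cite[Appendix C]{LSSY}. Since $|x|^2f'$ is nondecreasing on that ball, we have $|\nabla f|\lesssim a|x|^{-2}$. Hence
\begin{equation}\label{eq:f}
\|\nabla f\|_{6/5}\lesssim a\ell^{1/2},\qquad\|1-f\|_2^2\lesssim a^2\ell.
\end{equation}

For a point $x_j$, let $B_j$ be the ball of radius $\ell$ around it, and let $\sigma_j$ be the uniform probability measure on $\partial B_j$. Write $f_j=f(\cdot-x_j)$ and $V_j=V_n(\cdot-x_j)$. If $\psi\in W^{1,1}(B_j)$ vanishes on the hard core, integration by parts gives
\begin{equation}\label{eq:EL}
\int_{B_j}\nabla f_j\cdot\nabla\psi+\tfrac12V_jf_j\psi=\alpha\int\psi\,d\sigma_j,\qquad\alpha=\frac{4\pi a}{1-a/\ell}.
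\end{equation}
Note that $1\le2n\alpha\le1+Ca/\ell$. Put $\mathfrak q_j(g)=\int_{B_j}|\nabla g|^2+\frac12V_j|g|^2$. Then $\mathfrak q_j(f_j)=\alpha$. Applying \eqref{eq:EL} to $|g|$ and using the Cauchy-Schwarz inequality, we obtain Dyson's lemma:
\begin{equation}\label{eq:dyson}
\alpha\Big(\int|g|\,d\sigma_j\Big)^2\le\mathfrak q_j(g).
\end{equation}

\subsection{Coherent states}
We factor the bosonic Fock space as $\mathcal F(\operatorname{ran}\Pi_R)\otimes\mathcal F(\operatorname{ran}\Pi_R^\perp)$. For $u=\sum_{|q|\le R}u_qe_q$, let $\mathcal T\Psi(u)$ be the partial inner product of $\Psi$ with the normalized coherent state of $\sqrt n\,u$. The map $\mathcal T$ is an isometry into the $\mathcal F(\operatorname{ran}\Pi_R^\perp)$-valued $L^2$ functions for the measure $\prod_q(n/\pi)\,d^2u_q$.

\begin{lemma}\label{lem:coh}
Let $\Psi$ be a normalized $N$-particle state, and let $A=\Pi_RA\Pi_R$ satisfy $\|A\|\le R^2$. Then
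$$\big\|n^{-1}\mathcal T\dG(A)\Psi-\ang{u,Au}\mathcal T\Psi\big\|\lesssim L^8n^{-1/6}.$$
\end{lemma}
\begin{proof}
The creation operators satisfy $\mathcal Ta_q^*=\sqrt n\,\bar u_q\mathcal T$. Expanding the square, we find
$$\|(\mathcal Ta_q-\sqrt n\,u_q\mathcal T)\Phi\|^2=\|a_q^*\Phi\|^2-\|a_q\Phi\|^2=\|\Phi\|^2.$$
Taking $\Phi=a_{q'}^*\Psi$ gives $\|\mathcal Ta_{q'}^*a_q\Psi-n\bar u_{q'}u_q\mathcal T\Psi\|\lesssim\sqrt N$. There are $O(L^6R^6)$ pairs $(q,q')$, and $R^8n^{-1/2}\le n^{-1/6}$.
\end{proof}

\section{Energy-momentum bound}\label{sec:em}
In this section we prove two inequalities between quadratic forms.

\begin{proposition}\label{prop:lower}
We have
\begin{align}
\dG(|p|^2\Pi_R)+\frac n2\int_\Lambda\Theta(\rho_r)&\le K+\oo(H+N),\label{eq:lowa}\\
\dG(|p|^2\Pi_R)+\frac n2\|\Pi_S(\rho-1)\|_2^2&\le K+\oo(H+N).\label{eq:lowb}
\end{align}
\end{proposition}

\begin{proposition}\label{prop:landau}
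For every $0<\delta<1$ there is $p_*\in(0,1]$, depending only on $\delta$, such that
\begin{equation}\label{eq:landau}
K\ge(1-\delta)\sqrt2\,\min(|P|,p_*n)-\oo n.
\end{equation}
\end{proposition}

We record some consequences of Proposition \ref{prop:lower}. Since $H+N=K+3N/2$, we have $K\ge-\oo n$. Together with \eqref{eq:upper}, this gives $|E_0-N/2|\le\oo n$. From $\mathcal N_+\le L^2\dG(|p|^2\Pi_R)+R^{-2}H$ we obtain
\begin{equation}\label{eq:depl}
\frac{\mathcal N_+}{N}\le\frac{CK}{nL}+\oo.
\end{equation}
Let $W=\varepsilon\sum_jU_L(x_j)$ with $\varepsilon\le1$. The function $U_L$ has mean zero, $\|U_L\|_2\lesssim1$, and $\|(1-\Pi_S)U_L\|_\infty\le\oo$. Therefore
\begin{equation}\label{eq:W}
|W|\le C\varepsilon n\|\Pi_S(\rho-1)\|_2+\oo n\le\delta K+C\varepsilon^2n+\oo n.
\end{equation}
The same bound holds for translates and derivatives of $U_L$.

\subsection{A one-particle estimate}\label{sub:one}
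Fix $X=(x_2,\dots,x_N)$, and put
$$\mathfrak q_X(g)=\int_\Lambda|\nabla g|^2+\tfrac12\sum_{j\ge2}V_j|g|^2.$$
For symmetric $\Psi$ we have $\ang{\Psi,H\Psi}=N\int\mathfrak q_X(\Psi(\cdot,X))\,dX$.

Call $x_j$ \emph{isolated} if all other points of $X$ are at distance at least $2\ell$ from it. In each cube we select all the isolated points if there are at most $M'$ of them. Otherwise we select the $M'$ isolated points with the smallest indices. Let $I=I(X)$ be the set of selected indices. The balls $B_j$, $j\in I$, are disjoint. Define
$$\nu=\alpha\sum_{j\in I}\sigma_j,\qquad\bar\nu=\alpha r^{-3}\sum_Q\#\{j\in I:x_j\in Q\}\,\one_Q.$$
Then $0\le\bar\nu\le M$.

\begin{lemma}\label{lem:trace}
For $g,h\in H^1(\Lambda)$ we have $\big|\int\bar gh\,d\nu-\int\bar gh\,\bar\nu\,dx\big|\le\oo\|g\|_{H^1}\|h\|_{H^1}$.
\end{lemma}
\begin{proof}
By polarization we may take $h=g$. Fix a cube $Q$, and let $\nu_Q$ be the part of $\nu$ which comes from the points of $Q$. It has the same mass as $\bar\nu\one_Q$. Let $Q^*$ be the concentric cube of side $2r$, let $c$ be the mean of $g$ on $Q^*$, and put $G=\|\nabla g\|_{L^2(Q^*)}$. Then $\|g-c\|_{L^6(Q^*)}\lesssim G$. The trace inequality gives
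$$\int|g-c|^2d\sigma_j\lesssim\ell^{-3}\int_{B_j}|g-c|^2+\ell^{-1}\int_{B_j}|\nabla g|^2.$$
We sum over at most $M'$ disjoint balls and use H\"older's inequality. This yields
$$\int|g-c|^2d\nu_Q\lesssim\vartheta G^2,\qquad\vartheta=\frac{(M')^{2/3}}{n\ell}\sim n^{-37/300}.$$
Also $\int_Q|g-c|^2\bar\nu\lesssim Mr^2G^2\lesssim\vartheta G^2$. Hence the norms of $g$ in $L^2(\nu_Q)$ and in $L^2(\bar\nu\one_Q)$ differ by $O(\vartheta^{1/2}G)$. Their squares differ by
$$O\big(\vartheta G^2+(\vartheta M)^{1/2}G\|g\|_{L^2(Q)}\big).$$
We sum over $Q$ and note that $\vartheta M=\oo$.
\end{proof}

\begin{lemma}\label{lem:one}
We have $\mathfrak q_X(g)\ge\|\nabla\Pi_Rg\|_2^2+\int|g|^2\bar\nu-\oo\|g\|_{H^1}^2$.
\end{lemma}
\begin{proof}
Let $B=\bigcup_{j\in I}B_j$. Then $\int_B|\nabla\Pi_Rg|^2\lesssim N\ell^3R^3\|\nabla g\|_2^2\le\oo\|\nabla g\|_2^2$. It follows that
$$\|\nabla g\|_2^2-\|\nabla\Pi_Rg\|_2^2\ge\int_B|\nabla(1-\Pi_R)g|^2\ge\int_B|\nabla g|^2-\oo\|\nabla g\|_2^2.$$
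Thus $\mathfrak q_X(g)\ge\|\nabla\Pi_Rg\|_2^2+\sum_{j\in I}\mathfrak q_j(g)-\oo\|\nabla g\|_2^2$. The variance of $|g|$ with respect to $\sigma_j$ is $\lesssim\ell^{-1}\int_{B_j}|\nabla g|^2$, and $\alpha/\ell=\oo$. So \eqref{eq:dyson} gives
$$\sum_{j\in I}\mathfrak q_j(g)\ge\int|g|^2d\nu-\oo\|\nabla g\|_2^2.$$
Now apply Lemma \ref{lem:trace}.
\end{proof}

\subsection{The proof of Proposition \ref{prop:lower}}
Let $\bar\nu^{(i)}$ be the function $\bar\nu$ built from all particles except the $i$-th. By Lemma \ref{lem:one} and symmetry,
$$H\ge\dG(|p|^2\Pi_R)+\sum_i\bar\nu^{(i)}(x_i)-\oo(H+N).$$
Suppose that $Q$ contains $m$ particles, and that $z$ of them are counted by $Z$. For $x_i\in Q$ we have $\bar\nu^{(i)}(x_i)\ge(2nr^3)^{-1}\min(m-1-z,M')_+$. Moreover,
$$m\min(m-1-z,M')_+\ge m\min(m,M')-2M'(1+z).$$
This is clear if $m\le2M'$. If $m>2M'$, then either $1+z\ge m/2$ and the right side is nonpositive, or both minima equal $M'$.

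We sum over the cubes and use $\int\rho_r=L^3$. This gives
$$\sum_i\bar\nu^{(i)}(x_i)\ge\frac n2\int\rho_r\min(\rho_r,M)-M(L^3r^{-3}+Z)=\frac N2+\frac n2\int\Theta(\rho_r)-M(L^3r^{-3}+Z).$$
Now \eqref{eq:lowa} follows from \eqref{eq:Z}.

For \eqref{eq:lowb}, note that $\|(\rho_r-M)_+\|_1$ is at most $L^3$ and also at most $(M-2)^{-1}\int\Theta(\rho_r)$. Since $S^3/M=\oo$,
$$\|\Pi_S(\rho_r-1)\|_2\le\|\min(\rho_r,M)-1\|_2+CS^{3/2}\|(\rho_r-M)_+\|_1\le(1+\oo)\Big(\int\Theta(\rho_r)\Big)^{1/2}.$$
Furthermore, $\|\Pi_S(\rho-\rho_r)\|_2\lesssim S^{5/2}rL^3$ and $\|\Pi_S(\rho-1)\|_2\lesssim S^{3/2}L^3$. Since $S^4r=\oo$, we get
$$\|\Pi_S(\rho-1)\|_2^2\le(1+\oo)\int\Theta(\rho_r)+\oo.$$
Together with \eqref{eq:lowa}, this proves \eqref{eq:lowb}.\qed

\subsection{An inequality for classical fields}
For $u\in H^1(\Lambda)$, put
$$\mathcal E(u)=\|\nabla u\|_2^2+\tfrac12\|\Pi_S(|u|^2-1)\|_2^2,\qquad J(u)=\operatorname{Im}\int_\Lambda\bar u\nabla u.$$

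\begin{lemma}\label{lem:class}
For every $0<\delta<1$ there is $p_*\in(0,1]$ such that, for all $L\ge1$ and all $S$ large in terms of $\delta$,
$$\mathcal E(u)\ge(1-\delta)\sqrt2\,\min(|J(u)|,p_*).$$
\end{lemma}
\begin{proof}
We claim that if $\mathcal E=\mathcal E(u)$ is smaller than an absolute constant, then
\begin{equation}\label{eq:class}
\sqrt2\,|J(u)|\le\mathcal E\,\big(1+C\mathcal E^{1/2}+CS^{-1/2}\big)
\end{equation}
with an absolute constant $C$. The lemma follows by applying \eqref{eq:class} when $\mathcal E\le\sqrt2\,p_*$, with $p_*$ small.

After a phase rotation, $u=b+w$, where $b\ge0$ is a constant and $w=w_1+iw_2$ has mean zero. The scale-invariant Sobolev inequality gives $\|w\|_6\lesssim\mathcal E^{1/2}$. Put
\begin{equation}\label{eq:eta}
\eta=|u|^2-1=b^2-1+2bw_1+|w|^2.
\end{equation}
The mean of $\eta$ is $O(\mathcal E^{1/2})$, and the mean of $|w|^2$ is $O(\mathcal E)$. Hence $b=1+O(\mathcal E^{1/2})$. Since $\||w|^2\|_{\dot H^{1/2}}\lesssim\|\nabla|w|^2\|_{3/2}\lesssim\mathcal E$, we also have
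$$\|(1-\Pi_S)\eta\|_2\lesssim S^{-1/2}\mathcal E^{1/2}.$$

By \eqref{eq:eta}, $2bw_1$ is the difference of the mean-zero parts of $\eta$ and $|w|^2$. We multiply this identity by $w_1^3$ and integrate. Using $\|w_1\|_{9/2}^3\le\|w_1\|_4^2\|w_1\|_6$, we find
$$\|w_1\|_4^4\lesssim\|\eta\|_2\|w_1\|_6^3+\|w\|_6^2\|w_1\|_{9/2}^3\lesssim\mathcal E^2+\mathcal E^{3/2}\|w_1\|_4^2.$$
Thus $\|w_1\|_4^2\lesssim\mathcal E$.

Finally, $J=2\int w_1\nabla w_2$ and $\int w_2^2\nabla w_2=0$. So \eqref{eq:eta} gives
$$bJ=\int\eta\nabla w_2-\int w_1^2\nabla w_2.$$
The last integral is $O(\mathcal E^{3/2})$, and $\sqrt2\,\|\Pi_S\eta\|_2\|\nabla u\|_2\le\mathcal E$. This proves \eqref{eq:class}.
\end{proof}

\subsection{The proof of Proposition \ref{prop:landau}}
Since $K$ commutes with $P$, it suffices to consider a normalized $\Psi$ with $P\Psi=P_0\Psi$. We may assume that $\ang{\Psi,K\Psi}\le2n$. Then $\ang{\Psi,H\Psi}\lesssim N$, and so $\|(\Pi_R^\perp)_1\Psi\|\lesssim R^{-1}$. Let $\mu$ be the probability measure with density $\|\mathcal T\Psi(u)\|^2$.

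Lemma \ref{lem:coh} gives $\int\|\nabla u\|_2^2\,d\mu\le n^{-1}\ang{\Psi,\dG(|p|^2\Pi_R)\Psi}+\oo$.

Next let $A=e^{-iq\cdot x}$, and write $A-\Pi_RA\Pi_R=A\Pi_R^\perp+B$ with $B=\Pi_R^\perp A\Pi_R$. The vectors $\dG(A\Pi_R^\perp)\Psi$ and $\dG(B^*)\Psi$ have norm $\lesssim N/R$. Since $[\dG(B^*),\dG(B)]=\dG([B^*,B])$, we have $\|\dG(B)\Psi\|\lesssim N/R+\sqrt N$. By Lemma \ref{lem:coh},
$$\big\|n^{-1}\mathcal T\dG(A)\Psi-\ang{u,Au}\mathcal T\Psi\big\|\lesssim L^8R^{-1}.$$
We sum over $|q|\le S$ by Plancherel's theorem and use $S^3/R=\oo$. This gives
$$\int\|\Pi_S(|u|^2-1)\|_2^2\,d\mu\le\ang{\Psi,\|\Pi_S(\rho-1)\|_2^2\Psi}+\oo.$$
By \eqref{eq:lowb}, we conclude that $\ang{\Psi,K\Psi}\ge n\int\mathcal E\,d\mu-\oo n$.

The operator $P^\perp=\dG(p\,\Pi_R^\perp)$ acts on the second tensor factor, so it commutes with $\mathcal T$ and with functions of $u$. We have $\dG(p\,\Pi_R)\Psi=(P_0-P^\perp)\Psi$. Hence Lemma \ref{lem:coh} shows that $\|(J(u)-(P_0-P^\perp)/n)\mathcal T\Psi\|\le\oo$. Moreover $\ang{\Psi,|P^\perp|\Psi}\lesssim N/R$. Therefore
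$$\int|J(u)-P_0/n|\,d\mu\le\oo.$$
Integrating Lemma \ref{lem:class} against $\mu$ proves \eqref{eq:landau}.\qed

\section{Proof of the main result}\label{sec:main}
Write $P_e=e\cdot P$ and
$$H_s=K-sP_e+W.$$
This operator is self-adjoint on the domain of $H$. Up to a phase, the solution of \eqref{eq:schr} is $e^{-itv\cdot P}e^{-itH_s}\Psi_0$. The observables in \eqref{eq:main} are translation invariant, so in this section we replace $\Psi_t$ by $e^{-itH_s}\Psi_0$. Since $s|P_e|\le H/2+N$ and $\|W\|\lesssim N$,
\begin{equation}\label{eq:crude}
H_s\ge\tfrac12H-CN.
\end{equation}

Fix $\delta>0$ so small that $\sigma=(1-2\delta)(1-\delta)\sqrt2-s_0>0$, and put $P_*=p_*n$. On the range of $\one(P_e\le P_*)$ we have $sP_e\le s_0\min(|P|,P_*)$. On that subspace, \eqref{eq:W} and \eqref{eq:landau} give
\begin{equation}\label{eq:barrier}
H_s\ge\delta K+\sigma\min(|P|,P_*)-C\varepsilon^2n-\oo n.
\end{equation}
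Let $E_*=\sigma P_*/100$. We choose $\varepsilon_0\le1$ so small, and $n_0$ so large, that
\begin{equation}\label{eq:barrier2}
H_s\ge9E_*\quad\text{on the range of }\one\big(|P|\ge P_*/10,\ P_e\le P_*\big).
\end{equation}
Define
$$Q_-=\one(|P|\le P_*/3),\qquad Q_+=\one(P_e\ge2P_*/3),\qquad\mathcal P=\one(H_s\le E_*).$$
The following proposition applies to every state of low energy in the moving frame.

\begin{proposition}\label{prop:tunnel}
There are $c>0$ and a set $\Sigma\subset[0,s_0]$ of measure at most $e^{-c\Gamma}$ with the following property. If $|t|\le e^{c\Gamma}$, or if $s\notin\Sigma$ and $t\in\mathbb{R}$, then every $\Phi\in\operatorname{ran}\mathcal P$ satisfies
\begin{equation}\label{eq:tunnel}
\|(1-Q_-)e^{-itH_s}\Phi\|\le\|(1-Q_-)\Phi\|+e^{-c\Gamma}\|\Phi\|.
\end{equation}
\end{proposition}

\begin{proof}[Proof of Theorem \ref{thm:1}, assuming Proposition \ref{prop:tunnel}]
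We have $\|K\Psi_0\|\le\oo n$. Each component of $\Psi_0$ in an eigenspace of $P$ is again a ground state, so by \eqref{eq:landau} its momentum is at most $\oo n$. In particular, $Q_-\Psi_0=\Psi_0$. By \eqref{eq:lowb} and the first inequality in \eqref{eq:W}, we also have $\|W\Psi_0\|\le\oo n$. Therefore
$$\|H_s\Psi_t\|=\|H_s\Psi_0\|\le\oo n,\qquad\|(1-\mathcal P)\Psi_0\|\le\oo.$$

Put $\Psi'=Q_-\Psi_t$ and $\Psi''=(1-Q_-)\Psi_t$. Proposition \ref{prop:tunnel}, applied to $\Phi=\mathcal P\Psi_0$, gives $\|\Psi''\|\le\oo$ for the stated $s$ and $t$. Only $W$ couples $\Psi'$ to $\Psi''$, so
$$|\ang{\Psi',H_s\Psi'}|+|\ang{\Psi'',H_s\Psi''}|\le2\|H_s\Psi_t\|+2\|W\|\|\Psi''\|\le\oo n.$$
By \eqref{eq:barrier} and $K\ge-\oo n$, we obtain $\ang{\Psi',(K+|P|)\Psi'}\le C\varepsilon^2n+\oo n$. By \eqref{eq:crude} and $|P|\le H+N$, we obtain $\ang{\Psi'',(K+|P|)\Psi''}\le\oo n$. The operator $K+|P|$ commutes with $Q_-$, and $|E_0-N/2|\le\oo n$. This proves the first bound in \eqref{eq:main}. The second follows from \eqref{eq:depl}.
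\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:tunnel}]
\textbf{Step 1: Counting states.}
By \eqref{eq:crude} and the min-max principle, the number of eigenvalues of $H_s$ below $E_*+1$ is at most the number of free bosonic states with kinetic energy at most $CN$. Such a state is determined by the occupation numbers of the modes $q\ne0$. For $0<\beta\le1$, their number is at most
$$e^{C\beta N}\prod_{q\ne0}\big(1-e^{-\beta|q|^2}\big)^{-1}\le\exp\big(C\beta N+CL^3\beta^{-3/2}\big).$$
We take $\beta=n^{-2/5}$ and obtain the bound
$$\mathsf N=\exp(CL^3n^{3/5}).$$
It is uniform in $s$, and it also applies to compressions of $H_s$. Since $\kappa$ is small, $\log\mathsf N$ and $\log N$ are $o(\Gamma)$.

\textbf{Step 2: Decay in the barrier.}
Let $H_s\psi=E\psi$ with $\|\psi\|=1$ and $E\le E_*$. For $0<\lambda\le\gamma/4$, put
$$\phi(P)=\lambda\min\Big(|P|-\tfrac1{10}P_*,\ \tfrac9{10}P_*-P_e,\ P_*\Big)_+,\qquad G=e^{\phi(P)}-1.$$
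The function $\phi$ is bounded and $\lambda$-Lipschitz. The operator $G$ commutes with $K-sP_e$, and it is supported in the region of \eqref{eq:barrier2}. Hence
$$8E_*\|G\psi\|^2\le\ang{G\psi,(H_s-E)G\psi}=-\tfrac12\ang{\psi,[G,[G,W]]\psi}.$$
Write $W=\varepsilon\sum_qU_qT_q$, where $T_q=\sum_je^{iq\cdot x_j}$. The operator $T_q$ has norm at most $N$ and shifts $P$ by $q$. So $[G,[G,T_q]]=T_q\,(G(P+q)-G(P))^2$, and
$$(G(P+q)-G(P))^2\le\lambda^2|q|^2e^{\lambda|q|}\,e^{\phi(P+q)}e^{\phi(P)}.$$
Since $\sum_q|U_q||q|^2e^{\gamma|q|/2}\lesssim1$ uniformly in $L$, we get
$$8E_*\|G\psi\|^2\le CN\lambda^2\|e^\phi\psi\|^2\le2CN\lambda^2(\|G\psi\|^2+1).$$
We choose $\lambda$ to be a small multiple of $L^{-3/2}$, so that $2CN\lambda^2\le E_*$. Then $\|G\psi\|\le1$.

On the set $\mathcal B=\{|P|\ge P_*/5,\ P_e\le4P_*/5\}$ we have $\phi\ge\lambda P_*/10$. Thus there is $c_1>0$ such that
\begin{equation}\label{eq:agmon}
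\|\one_{\mathcal B}(P)\psi\|\le e^{-2c_1\Gamma}.
\end{equation}

Outside $\mathcal B$, either $|P|<P_*/5$ or $P_e>4P_*/5$. Such a momentum is at distance at least $2P_*/15$ from the boundaries of the regions which define $Q_-$ and $Q_+$. So only the terms of $W$ with $|q|\ge2P_*/15$ contribute to $[W,Q_\pm](1-\one_{\mathcal B}(P))$. This operator therefore has norm $\lesssim Ne^{-\gamma P_*/15}$. Combining this with \eqref{eq:agmon}, and decreasing $c_1$ if necessary, we obtain
\begin{equation}\label{eq:comm}
\|[H_s,Q_\pm]\psi\|=\|[W,Q_\pm]\psi\|\le\tau,\qquad\tau=e^{-c_1\Gamma}.
\end{equation}

\textbf{Step 3: Exponentially long times.}
By Step 1 and \eqref{eq:comm}, we have $\|[H_s,Q_-]\mathcal P\|\le\mathsf N^{1/2}\tau$. Duhamel's formula then gives \eqref{eq:tunnel}, with error $|t|\mathsf N^{1/2}\tau\|\Phi\|$. This suffices for $|t|\le e^{c\Gamma}$ if $c$ is small.

\textbf{Step 4: Removing resonances.}
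Let $H_s^\pm$ be the compression of $H_s$ to $\operatorname{ran}Q_\pm$. Let $\lambda_m^\pm(s)$, $m\ge1$, be its eigenvalues in increasing order. We have $P_e\le P_*/3$ on $\operatorname{ran}Q_-$ and $P_e\ge2P_*/3$ on $\operatorname{ran}Q_+$. By the min-max principle, $\lambda_m^-(s)+sP_*/3$ is nondecreasing in $s$, and $\lambda_m^+(s)+2sP_*/3$ is nonincreasing. So each difference $\lambda_m^--\lambda_{m'}^+$ increases at a rate of at least $P_*/3$. Consequently the set
$$\Sigma=\big\{s\in[0,s_0]:\ |\lambda_m^-(s)-\lambda_{m'}^+(s)|\le2\tau^{1/2}\text{ for some }m,m'\le\mathsf N\big\}$$
has measure at most $12\mathsf N^2\tau^{1/2}/P_*\le e^{-c\Gamma}$.

\textbf{Step 5: All times.}
Let $s\notin\Sigma$, and let $\psi$ be as in Step 2. By \eqref{eq:comm}, we have $\|(H_s^\pm-E)Q_\pm\psi\|\le\tau$. Suppose that $\|Q_-\psi\|$ and $\|Q_+\psi\|$ were both at least $\tau^{1/2}$. Then both $H_s^-$ and $H_s^+$ would have an eigenvalue within $\tau^{1/2}$ of $E$. By Step 1, the indices of these eigenvalues would be at most $\mathsf N$. This contradicts $s\notin\Sigma$.

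Since $1-Q_--Q_+\le\one_{\mathcal B}(P)$, it follows that
$$\|(1-Q_-)\psi\|\le2\tau^{1/2}\qquad\text{or}\qquad\|Q_-\psi\|\le\tau^{1/2}.$$
We split an orthonormal eigenbasis of $\operatorname{ran}\mathcal P$ according to this alternative. This gives $\mathcal P=\mathcal P_{\rm in}+\mathcal P_{\rm out}$, where both projections commute with $H_s$ and
$$\|(1-Q_-)\mathcal P_{\rm in}\|+\|\mathcal P_{\rm out}Q_-\|\le3(\mathsf N\tau)^{1/2}.$$
For all $t\in\mathbb{R}$ we conclude that
$$\|(1-Q_-)e^{-itH_s}\Phi\|\le\|(1-Q_-)\mathcal P_{\rm in}\|\|\Phi\|+\|\mathcal P_{\rm out}\Phi\|\le\|(1-Q_-)\Phi\|+3(\mathsf N\tau)^{1/2}\|\Phi\|.\qedhere$$
\end{proof}

\section{The supersonic case and the proof of Theorem \ref{thm:2}}\label{sec:super}
In this section $L$, $v$ and a bounded time interval are fixed, and $0<\varepsilon\le1$. Constants may depend on these fixed data, and polynomially on the wave vector $q$. We write $A\approx B$ if $A-B=O(\varepsilon^2)+o(1)$ as $n\to\infty$, uniformly on the time interval.

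We return to the solution $\Psi=\Psi_t$ of \eqref{eq:schr}, and we put $W_t=\varepsilon\sum_jU_L(x_j-vt)$. The energy balance reads
\begin{equation}\label{eq:balance}
\ang{K}_t-\ang{K}_0=\ang{W_0}_0-\ang{W_t}_t+\int_0^t\ang{\partial_{t'}W_{t'}}_{t'}\,dt'.
\end{equation}
By \eqref{eq:W} and Gronwall's inequality, $\ang{K}_t/n\approx0$. Let $\Psi^\perp$ be the part of $\Psi$ which has mean zero in $x_1$. Then \eqref{eq:lowa} and \eqref{eq:depl} give
\begin{equation}\label{eq:apriori}
\ang{H}_t\lesssim N,\qquad\|\Psi^\perp\|^2\approx0,\qquad\Big\langle\int\Theta(\rho_r)\Big\rangle_t\approx0.
\end{equation}

Write $x=x_1$, $X=(x_2,\dots,x_N)$ and $g=\Psi(\cdot,X)$. Let $F=\min_{j\ge2}f_j(x)$ be Dyson's factor. We define the bare and the dressed annihilation operators
$$A_q\Psi(X)=\int\bar e_q\,g\,dx,\qquad\mathcal A_q\Psi(X)=\int\bar e_q\,F\,g\,dx.$$
By \eqref{eq:f}, we have $\sup_X\|1-F\|_2=o(1)$, and hence $\|\mathcal A_q-A_q\|=o(1)$.

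Let $\mathfrak h_N$ and $\mathfrak h_{N-1}$ be the energy forms of $N$ and $N-1$ particles with the same potential $V_n$. Any function $\Phi=\mathcal A_{q'}\Psi$ lies in the domain of $\mathfrak h_{N-1}$, and it satisfies $|\Phi(X)|\le\|g\|_2$ and $\|\nabla_j\Phi\|\lesssim1$. The function $e_qF\Phi$ lies in the domain of $\mathfrak h_N$, apart from symmetry. We define
$$D_q(\Phi)=\mathfrak h_N(\Psi,e_qF\Phi)-\mathfrak h_{N-1}(\mathcal A_q\Psi,\Phi).$$

\begin{lemma}\label{lem:dress}
Let $\varrho_q(X)=N^{-1}\sum_{j\ge2}e^{iq\cdot x_j}$ for $q\ne0$, and let $\varrho_0=0$. For $\Phi$ as above,
$$D_q(\Phi)\approx(|q|^2+1)\ang{A_q\Psi,\Phi}+\ang{A_0\Psi,\varrho_q\Phi}.$$
\end{lemma}
\begin{proof}
Write $\varphi=e_q$. The interactions within $X$ cancel, and we find $D_q(\Phi)=D_1+D_2-D_3$, where
\begin{align*}
D_1&=\int\Phi\Big(\int\nabla\bar g\cdot\nabla(\varphi F)+\tfrac12\sum_jV_j\bar g\varphi F\,dx\Big)dX,\\
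D_2&=\sum_j\iint\varphi\,\Phi\,\big(\nabla_j\bar\Psi\cdot\nabla_jF+\tfrac12V_j\bar\Psi F\big),\qquad
D_3=\sum_j\iint\varphi\,\bar\Psi\,\nabla_jF\cdot\nabla_j\Phi.
\end{align*}
We use the notation of Subsection \ref{sub:one}. Let $\mathbb E$ denote integration against $\|g\|_2^2\,dX$. Let $Y(X)$ be the number of $j\notin I$, plus the number of points of $X$ which have another one within distance $3\ell$. Then $Y\le2Z+n\|(\rho_r-M)_+\|_1$. So $\mathbb EY=o(n)$ by \eqref{eq:Z} and \eqref{eq:apriori}. The Cauchy-Schwarz inequality gives
\begin{equation}\label{eq:small}
\int|\Phi|\,(Y/n)^{1/2}\,\mathfrak q_X(g)^{1/2}\,dX=o(1).
\end{equation}
By \eqref{eq:f} and Sobolev's inequality, we also have
\begin{equation}\label{eq:small2}
\sum_j\iint|\Psi||\nabla f_j|\big(|\Phi|+|\nabla_j\Phi|\big)\lesssim Na\ell^{1/2}=o(1).
\end{equation}
In particular, $D_3=o(1)$.

\textbf{The term $D_1$.}
We may replace $F\nabla\varphi$ by $\nabla\varphi$. On $\bigcup_{j\notin I}B_j$, the integral of $|\nabla F|^2+\frac12\sum_jV_jF^2$ is at most $\alpha Y$. So the remaining terms contribute $o(1)$ from this set, by \eqref{eq:small}. For $j\in I$ we have $F=f_j$ on $B_j$. There we apply \eqref{eq:EL} to $\bar g\varphi$, and we bound the term containing $\nabla\varphi$ by \eqref{eq:small2}. This gives
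$$D_1=\int\Phi\Big(\int\nabla\bar g\cdot\nabla\varphi\,dx+\int\bar g\varphi\,d\nu\Big)dX+o(1).$$

\textbf{The term $D_2$.}
Let $d_j$ be the distance from $x_j$ to the other points of $X$. Put $\chi_j=\min(1,(d_j/\ell-2)_+)$, and insert $1=\chi_j+(1-\chi_j)$ in the $j$-th term.

The gradient $\nabla_jF$ vanishes unless $x_j$ is the nearest neighbour of $x_1$ and $|x_1-x_j|<\ell$. Call this event $\Omega_j$. Almost everywhere, at most twelve particles have a given particle as their nearest neighbour within distance $\ell$. Exchanging $x_1$ and $x_j$, we obtain
$$\sum_j\int_{\Omega_j}|\nabla_j\Psi|^2\le12\|\nabla_1\Psi\|^2\lesssim1.$$
Also $\sum_j\int V_j|\Psi|^2\lesssim1$. By the Cauchy-Schwarz inequality, the part of $D_2$ containing $1-\chi_j$ is $O((\alpha\,\mathbb EY)^{1/2})=o(1)$.

Where $\chi_j\ne0$, the point $x_j$ is isolated, and we may replace $F$ by $f_j$ in the $j$-th term. We apply \eqref{eq:EL} in the variable $x_j$ to the function $\bar\Psi\chi_j\Phi$. After Fubini's theorem, this part of $D_2$ becomes
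$$\int\Phi\sum_j\chi_j\,\alpha\int\bar g\varphi\,d\sigma_j\,dX-\sum_j\iint\varphi\,\bar\Psi\,\nabla_jf_j\cdot\big(\chi_j\nabla_j\Phi+\Phi\nabla_j\chi_j\big).$$
The term containing $\nabla_j\Phi$ is $o(1)$ by \eqref{eq:small2}. For the last term, we compare $|g|$ with its mean on $\partial B_j$. Using \eqref{eq:f}, \eqref{eq:dyson} and the Sobolev-Poincar\'e inequality on $B_j$, we get
$$\int_{B_j}|g||\nabla f_j|\lesssim a\ell\int|g|\,d\sigma_j+a\ell^{1/2}\|\nabla g\|_{L^2(B_j)}\lesssim\ell\,a^{1/2}\mathfrak q_j(g)^{1/2}.$$
We have $|\nabla_j\chi_j|\le1/\ell$. At most $Y$ indices have $\nabla_j\chi_j\ne0$, and their balls are disjoint. So the last term is $o(1)$ by \eqref{eq:small}.

Similarly, $\chi_j\ne\one(j\in I)$ for at most $Y$ indices, all of which are isolated. By \eqref{eq:dyson} and \eqref{eq:small}, we may replace $\chi_j$ by $\one(j\in I)$ in the first term. Thus
$$D_2=\int\Phi\int\bar g\varphi\,d\nu\,dX+o(1).$$

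\textbf{The main term.}
By Lemma \ref{lem:trace} we may replace $\nu$ by $\bar\nu$. Let $m_X=\min(\rho_r^X,M)$, where $\rho_r^X$ is defined like $\rho_r$ but without the particle $x_1$. Then $|2\bar\nu-m_X|\lesssim M$ and $\|2\bar\nu-m_X\|_1\lesssim Z/n+a/\ell$. By \eqref{eq:Z}, we get $\mathbb E\|2\bar\nu-m_X\|_2^2=o(1)$. Hence
$$D_q(\Phi)=(|q|^2+1)\ang{A_q\Psi,\Phi}+\int\Phi\int(m_X-1)\,\bar g\varphi\,dx\,dX+o(1).$$
Since $|\rho_r-\rho_r^X|\le(nr^3)^{-1}$, \eqref{eq:apriori} gives $\mathbb E\|m_X-1\|_2^2\approx0$. So the mean-zero part of $g$ contributes
$$O\big((\mathbb E\|m_X-1\|_2^2)^{1/2}\|\Psi^\perp\|\big)\approx0$$
to the last integral. The mean of $g$ is $L^{-3/2}A_0\Psi$, and
$$L^{-3/2}\int(m_X-1)\varphi\,dx=\varrho_q+O\big(r+\|(\rho_r^X-M)_+\|_1\big).$$
The error has expectation $o(1)$. This proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:2}]
For $q\ne0$, put
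$$z_q=\ang{\mathcal A_0\Psi_t,\mathcal A_q\Psi_t},\qquad y_q=\ang{\Psi_t,e^{-iq\cdot x_1}\Psi_t}.$$
By \eqref{eq:apriori}, we have
$$y_q\approx z_q+\bar z_{-q},\qquad\ang{A_0\Psi,\bar\varrho_qA_0\Psi}\approx y_q.$$

We differentiate $z_q$ in time. Since $\Psi$ is symmetric, $\ang{H\Psi,\Xi}=\mathfrak h_N(\Psi,\Xi)$ also for nonsymmetric $\Xi$ of finite energy. The terms containing $\mathfrak h_{N-1}$ cancel, and so do the terms in which the obstacle acts on $X$. The obstacle acting on $x_1$ contributes $\varepsilon U_qe^{-iq\cdot vt}+O(\varepsilon\|\Psi^\perp\|)+o(1)$. By Lemma \ref{lem:dress},
$$i\dot z_q\approx\overline{D_q(\mathcal A_0\Psi)}-D_0(\mathcal A_q\Psi)+\varepsilon U_qe^{-iq\cdot vt}\approx(|q|^2+1)z_q+\bar z_{-q}+\varepsilon U_qe^{-iq\cdot vt}.$$
Also $z_q(0)=o(1)$ by \eqref{eq:depl}. We solve this linear system for the pair $(z_q,\bar z_{-q})$ and find
$$y_q(t)\approx-2\varepsilon|q|^2U_q\int_0^t\frac{\sin\big(\omega(q)(t-t')\big)}{\omega(q)}\,e^{-iq\cdot vt'}\,dt'.$$

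We have $\ang{W_t}_t=\varepsilon N\sum_q\bar U_qe^{iq\cdot vt}y_q(t)$, and there is a similar formula for $\ang{\partial_tW_t}_t$. We insert these into \eqref{eq:balance}. The errors can be summed over $q$ because $U_q$ decays exponentially and $|y_q|\le1$. After an integration by parts in time, we obtain
$$\frac{\ang{H}_t-E_0}{N}=2\varepsilon^2\sum_{q\ne0}|q|^2|U_q|^2\int_0^t\!\int_0^{t'}\cos\big(\omega(q)t''\big)\,e^{iq\cdot vt''}\,dt''\,dt'+O(\varepsilon^3)+o(1).$$
By the symmetry $q\to-q$, the integrand may be replaced by $\cos((\omega(q)-q\cdot v)t'')$. Since $N=nL^3$ and $U_q=L^{-3}\widehat U(q)$, this proves \eqref{eq:work}.

As $L\to\infty$, the Riemann sum \eqref{eq:WL} converges to
$$\frac{2}{(2\pi)^3}\int_{\mathbb{R}}\frac{1-\cos t\beta}{\beta^2}\,d\mathfrak m(\beta),$$
where $\mathfrak m$ is the image of $|q|^2|\widehat U(q)|^2dq$ under $\beta=\omega(q)-q\cdot v$. For fixed $|q|$, the variable $\beta$ is an affine function of the cosine of the angle between $q$ and $v$, with slope $-|q||v|$. Polar coordinates therefore show that $\mathfrak m$ has a bounded density which is continuous at $\beta=0$. The functions $(1-\cos t\beta)/(\pi t\beta^2)$ form an approximate identity as $t\to\infty$. This gives the limit in \eqref{eq:drag}.

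If $|v|>\sqrt2$, the surface $\omega(q)=q\cdot v$ meets every small sphere around the origin in a circle. If $\widehat U(0)\ne0$, the density of $\mathfrak m$ at $0$ is therefore positive. It follows that $\mathcal W_L(t)$ is unbounded in $(L,t)$, and the last assertion follows from \eqref{eq:work}.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AP} G. E. Astrakharchik, L. P. Pitaevskii, \emph{Motion of a heavy impurity through a Bose-Einstein condensate}, Phys. Rev. A \textbf{70} (2004), 013608.

\bibitem{BdOS} N. Benedikter, G. de Oliveira, B. Schlein, \emph{Quantitative derivation of the Gross-Pitaevskii equation}, Comm. Pure Appl. Math. \textbf{68} (2015).

\bibitem{BGS} F. B\'ethuel, P. Gravejat, J.-C. Saut, \emph{Travelling waves for the Gross-Pitaevskii equation II}, Comm. Math. Phys. \textbf{285} (2009).

\bibitem{Bloch} F. Bloch, \emph{Superfluidity in a ring}, Phys. Rev. A \textbf{7} (1973).

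\bibitem{BBCS} C. Boccato, C. Brennecke, S. Cenatiempo, B. Schlein, \emph{Bogoliubov theory in the Gross-Pitaevskii limit}, Acta Math. \textbf{222} (2019).

\bibitem{BK} C. Brennecke, W. Kroschinsky, \emph{Derivation of the Gross-Pitaevskii dynamics through renormalized excitation number operators}, arXiv:2407.10650.

\bibitem{BS} C. Brennecke, B. Schlein, \emph{Gross-Pitaevskii dynamics for Bose-Einstein condensates}, Anal. PDE \textbf{12} (2019).

\bibitem{CDZ} H. D. Cornean, J. Derezi\'nski, P. Zi\'n, \emph{On the infimum of the energy-momentum spectrum of a homogeneous Bose gas}, J. Math. Phys. \textbf{50} (2009).

\bibitem{DL} C. Dietze, J. Lee, \emph{Uniform in time convergence to Bose-Einstein condensation for a weakly interacting Bose gas with an external potential}, in: Quantum Mathematics II, Springer, 2023.

\bibitem{ESY} L. Erd\H{o}s, B. Schlein, H.-T. Yau, \emph{Derivation of the Gross-Pitaevskii equation for the dynamics of Bose-Einstein condensate}, Ann. of Math. \textbf{172} (2010).

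\bibitem{FG1} J. Fr\"ohlich, Z. Gang, \emph{Ballistic motion of a tracer particle coupled to a Bose gas}, Adv. Math. \textbf{259} (2014).

\bibitem{FG2} J. Fr\"ohlich, Z. Gang, \emph{Emission of Cherenkov radiation as a mechanism for Hamiltonian friction}, Adv. Math. \textbf{264} (2014).

\bibitem{GSS} P. Gressman, V. Sohinger, G. Staffilani, \emph{On the uniqueness of solutions to the periodic 3D Gross-Pitaevskii hierarchy}, J. Funct. Anal. \textbf{266} (2014).

\bibitem{JMS} G. Jona-Lasinio, F. Martinelli, E. Scoppola, \emph{New approach to the semiclassical limit of quantum mechanics I}, Comm. Math. Phys. \textbf{80} (1981).

\bibitem{LPS} J. Lampart, P. Pickl, S. Spruck, \emph{Effective dynamics for the Bose polaron in the large-volume mean-field limit}, arXiv:2604.11976.

\bibitem{Landau} L. D. Landau, \emph{The theory of superfluidity of helium II}, J. Phys. USSR \textbf{5} (1941).

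\bibitem{LS} E. H. Lieb, R. Seiringer, \emph{Derivation of the Gross-Pitaevskii equation for rotating Bose gases}, Comm. Math. Phys. \textbf{264} (2006).

\bibitem{LSSY} E. H. Lieb, R. Seiringer, J. P. Solovej, J. Yngvason, \emph{The mathematics of the Bose gas and its condensation}, Oberwolfach Seminars \textbf{34}, Birkh\"auser, 2005.

\bibitem{LSY} E. H. Lieb, R. Seiringer, J. Yngvason, \emph{Superfluidity in dilute trapped Bose gases}, Phys. Rev. B \textbf{66} (2002), 134529.

\bibitem{Maris} M. Mari\c{s}, \emph{Traveling waves for nonlinear Schr\"odinger equations with nonzero conditions at infinity}, Ann. of Math. \textbf{178} (2013).

\bibitem{OAI} OpenAI, \emph{Ground-state condensation in the dilute hard-sphere gas}, preprint (2026), github.com/openai/math.

\bibitem{Pickl} P. Pickl, \emph{Derivation of the time dependent Gross-Pitaevskii equation with external fields}, Rev. Math. Phys. \textbf{27} (2015).

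\bibitem{Sei} R. Seiringer, \emph{The excitation spectrum for weakly interacting bosons}, Comm. Math. Phys. \textbf{306} (2011).

\bibitem{Simon} B. Simon, \emph{Semiclassical analysis of low lying eigenvalues IV. The flea on the elephant}, J. Funct. Anal. \textbf{63} (1985).

\bibitem{So} V. Sohinger, \emph{A rigorous derivation of the defocusing cubic nonlinear Schr\"odinger equation on $\mathbb{T}^3$ from the dynamics of many-body quantum systems}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire \textbf{32} (2015).

\bibitem{YNL} C. Yin, R. Nandkishore, A. Lucas, \emph{Eigenstate localization in a many-body quantum system}, Phys. Rev. Lett. \textbf{133} (2024).

\end{thebibliography}

\end{document}
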